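\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\rkone}{\mathbf{R_1}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\T}{^{\mathrm{T}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Wong lattices and parallel algorithms\\ for Edmonds' problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Edmonds' problem asks for the maximum rank in a linear space of matrices. Ivanyos, Karpinski, Qiao and Santha showed how to find a matrix of maximum rank in deterministic polynomial time when the space is spanned by unknown rank one matrices. We prove that this search problem is in deterministic $\NC$, even if the space is translated by an arbitrary matrix.

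The same argument gives an explicit hitting set of size $(nm)^{O(\log n)}$ for all such spaces of $n\times n$ matrices, presented by any $m$ spanning matrices, over every sufficiently large field. In particular we hit the orbits of read-once determinants, of the determinant and of iterated matrix multiplication. We also show that a maximum common independent set of two linear matroids can be found in deterministic $\NC$.

Our framework is a valuated version of the second Wong sequence. We use it to show that one step along an explicit curve halves the multiplicity of a zero of the determinant.
\end{abstract}

\section{Introduction}

The problem of computing the rank of a matrix of linear forms goes back to Edmonds~\cite{Edm}. A random substitution solves it, even in parallel~\cite{Lov79}, while a deterministic polynomial-time solution would imply circuit lower bounds~\cite{KI}. The basic tractable case is that of rank one coefficients, which contains bipartite matching and linear matroid intersection~\cite{Lov89}. This paper is about the parallel and the black-box complexity of that case.

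Let $M(n,\F)$ be the space of $n\times n$ matrices over a field $\F$. Following~\cite{IKQS}, a matrix space $\cB=\langle B_1,\dots,B_m\rangle\leq M(n,\F)$ belongs to the class $\rkone$ if it is spanned by rank one matrices over some extension of $\F$. These rank one matrices are not part of the input, and no efficient way of finding them is known. For $A\in M(n,\F)$, let $\rk(A+\cB)$ be the rank of $A+\sum_j z_jB_j$ over $\F(z_1,\dots,z_m)$. The \emph{symbolic matrix rank} problem (SMR) is to compute this number. The \emph{constructive} SMR is to find a matrix of that rank in $A+\cB$.

Ivanyos, Karpinski, Qiao and Santha~\cite{IKQS} solved the constructive SMR for $\rkone$ in polynomial time over fields with at least $n+1$ elements. Their algorithm raises the rank by augmentations, one after another, and it needs to see the matrices. We remove each of these two restrictions. Below, $\NC$ refers to uniform Boolean circuits of polynomial size and polylogarithmic depth, and a finite field is given by an irreducible polynomial over its prime field.

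\begin{theorem}\label{thm:nc}
Let $\F$ be $\Q$ or a finite field with at least $n+1$ elements. Given $A,B_1,\dots,B_m\in M(n,\F)$ with $\cB=\langle B_1,\dots,B_m\rangle\in\rkone$, a matrix of maximum rank in $A+\cB$ can be found in deterministic $\NC$.
\end{theorem}

\begin{theorem}\label{thm:hit}
There is a polynomial $q(n,m)$ with the following property. For every field $\F$ with at least $q(n,m)$ elements there is an explicit set $\cH\subseteq\F^m$ of size $(2nm)^{O(\log 2n)}$ such that
\[
\max_{a\in\cH}\ \rk\Big(A+\sum_{j=1}^m a_jB_j\Big)=\rk(A+\cB)
\]
for all $A,B_1,\dots,B_m\in M(n,\F)$ with $\cB=\langle B_1,\dots,B_m\rangle\in\rkone$.
\end{theorem}

An invertible affine change of the variables translates $A$ and leaves $\cB$ unchanged. Hence Theorem~\ref{thm:hit} has the following consequence.

\begin{corollary}\label{cor:orbit}
The set $\cH$ contains a non-root of $f(Tz+c)$ for every nonzero $f=\det(A+\sum_{j=1}^m z_jC_j)$ with $n\times n$ matrices $C_j$ of rank at most one, every invertible $T$ and every $c$.
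\end{corollary}

The determinant and iterated matrix multiplication have this form. So we obtain quasi-polynomial hitting sets for their orbits, which were asked for by Saha and Thankey~\cite{ST}.

When the rank one generators are given, one wants a combinatorial solution rather than a numerical one. Our tools provide this too.

\begin{theorem}\label{thm:matroid}
For two matroids represented over $\Q$ or over a finite field, a maximum common independent set can be found in deterministic $\NC$. So can a common base of minimum weight, if there is a common base and the weights are polynomially bounded integers.
\end{theorem}

We comment briefly on the method. Suppose that $A+\cB$ contains nonsingular matrices, and let $X$ be a generic element of $\cB$. We measure the distance of $A$ from being nonsingular by the order of vanishing $\mu(A)\le n$ of $\det(A+\tau X)$ at $\tau=0$. For bipartite matching this is the least number of new edges needed to complete the current matching. Our main lemma says that adding to $A$ a generic point of an explicit curve, suitably scaled, at least halves $\mu$. So $O(\log n)$ steps suffice.

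To prove the lemma we evaluate the curve at a nilpotent Jordan block. This gives commuting triangular Toeplitz matrices, whose lower left corners nevertheless behave like generic noncommuting matrices. The corners can do half of the work of $X$. To carry this saving back from matrices to scalars, we need a certificate for $\mu$ that does not change along the curve. A valuated Wong sequence supplies it.

\subsection{Comparison with previous works}

For given rank one generators, sequential deterministic algorithms for the constructive SMR appear in~\cite{Geelen,HKM,IKS}. Gurjar and Thierauf~\cite{GT}, extending Fenner, Gurjar and Thierauf~\cite{FGT}, put linear matroid intersection in quasi-$\NC$ and gave a quasi-polynomial hitting set. Their construction assigns weights to the rank one generators, so it does not survive a change of basis. Hitting sets for orbits were studied in~\cite{MS,ST,BG}. To our knowledge those results do not cover the classes in Corollary~\ref{cor:orbit}.

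The closest earlier work is the recent theorem of Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT} that bipartite matching is in $\NC$; see also Kopparty and Saraf~\cite{KS}. They also compute the noncommutative rank in $\NC$, and hence solve the decision versions of linear matroid intersection. By Lov\'asz's theorem~\cite{Lov89} this covers the non-constructive SMR for $\rkone$. What is new in Theorems~\ref{thm:nc} and~\ref{thm:matroid} is the search. For linear matroid intersection, the best parallel search algorithm with polynomially many processors that we know of is the randomized, pseudo-deterministic one of Ghosh and Gurjar~\cite{GG}.

Several ingredients are adapted from elsewhere. The idea of approximating the noncommutative rank by one explicit, slightly rectangular blow-up is from~\cite{CGGRT}. We need blow-ups of Toeplitz shape, so we prove our own version, Lemma~\ref{lem:toeplitz}. Its proof combines the classical Wronskian argument for Hermite--Pad\'e approximation of logarithms (see~\cite{Mahler}) with the folded Wronskian of~\cite{FS,GK}. Related Wronskian arguments give the noncommutative hitting sets of~\cite{OAI,BLM}. The lattices of Section~\ref{sec:lattice} are a form of Frank's weight splitting~\cite{Frank} and of Hirai's duality for degrees of determinants~\cite{Hirai}. The girth doubling in Section~\ref{sec:matroid} is that of~\cite{FGT,GT}, and making it adaptive follows~\cite{GoGr,GG}.

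Our results do not settle Edmonds' problem in general, nor the parallel complexity of matching in non-bipartite graphs. Section~\ref{sec:concl} explains where the method stops.

\paragraph{Organization.} Section~\ref{sec:lattice} introduces Wong lattices. Section~\ref{sec:toeplitz} constructs the Toeplitz blow-ups and uses them to compute orders of vanishing. Section~\ref{sec:halving} proves the halving lemma and Theorems~\ref{thm:nc} and~\ref{thm:hit}. Section~\ref{sec:matroid} proves Theorem~\ref{thm:matroid}.

\section{Wong lattices for rank-$1$ spanned matrix spaces}\label{sec:lattice}

We write $\val$ for the order in $\tau$ of a Laurent series, and for the minimum order of the entries of a vector. Let $N$ be an $s\times s$ matrix over $\K[[\tau]]$, where $\K$ is a field. We denote by $\kappa_k(N)$ the dimension over $\K$ of the kernel of $N$ acting on $(\K[\tau]/\tau^k)^s$. This is the corank of an $sk\times sk$ block Toeplitz matrix made of the coefficients of $N$. We use two facts repeatedly.
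\begin{itemize}
\item If $\val\det N\le k$, then $\kappa_k(N)=\val\det N$, by the Smith normal form.
\item The number $\kappa_k(N)$ is unchanged by extending $\K$. It cannot decrease when parameters, on which $N$ depends polynomially, are specialized.
\end{itemize}

Fix column vectors $l_i,r_i\in\K^n$, integers $w_i\ge0$ and indeterminates $x_i$, for $i=1,\dots,p$. For $A\in M(n,\K)$ put
\[
M=M_A=A+\sum_{i=1}^p\tau^{w_i}x_i\,l_ir_i\T .
\]
Assume $\det M\ne0$, and let $\mu=\val\det M$, $G=M^{-1}$ and $\cO=\K(x)[[\tau]]$. Define the \emph{potentials} of $A$ by
\begin{equation}\label{eq:potential}
\alpha_i=w_i+\val(r_i\T G)\quad\text{if } r_i\neq0,\qquad \alpha_i=0\quad\text{if } r_i=0 .
\end{equation}
The \emph{Wong lattices} of $A$ are the $\cO$-modules
\[
\Lambda=\cO^n+\sum_i\cO\,\tau^{\alpha_i}l_i,\qquad \Lambda'=G\Lambda .
\]
They arise as in the second Wong sequence of~\cite{IKQS}: start from $\cO^n$, take the preimage under $M$, and add its images under the maps $\tau^{w_i}l_ir_i\T$. The next lemma says that the sequence stops after this one step. Note that $\Lambda$ depends on $A$ only through the integers $\alpha_i$.

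\begin{lemma}\label{lem:lattice}
The Wong lattices have the following properties.
\begin{enumerate}
\item $\val(r_i\T y)\ge\alpha_i-w_i$ for all $y\in\Lambda'$ and all $i$.
\item The matrices $\tau^{w_i}l_ir_i\T$ and $A$ map $\Lambda'$ into $\Lambda$.
\item $\cO^n\subseteq\Lambda'\subseteq\tau^{-2\mu}\cO^n$, and $\dim(\Lambda'/\cO^n)=\dim(\Lambda/\cO^n)+\mu$, with dimensions taken over $\K(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We may assume $r_i\ne0$. For $y\in G\cO^n$ the claim is the definition of $\alpha_i$. This includes $y=\tau^{\alpha_j}Gl_j$ when $r_j=0$. For the other generators $y=\tau^{\alpha_j}Gl_j$, use
\[
\frac{\partial}{\partial x_j}\,(r_i\T G)=-\tau^{w_j}\,(r_i\T Gl_j)\,r_j\T G .
\]
The derivative acts on each coefficient of a Laurent series in $\tau$, so it does not lower the order. Therefore
\[
\alpha_i-w_i=\val(r_i\T G)\le w_j+\val(r_i\T Gl_j)+\val(r_j\T G)=\val(r_i\T y).
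\]

2. By part 1, $\tau^{w_i}l_ir_i\T\Lambda'\subseteq\cO\tau^{\alpha_i}l_i\subseteq\Lambda$. Since $M\Lambda'=\Lambda$, we also get $A\Lambda'\subseteq\Lambda$.

3. From $M\cO^n\subseteq\cO^n\subseteq\Lambda$ we get $\cO^n\subseteq\Lambda'$. By Cramer's rule the entries of $G$ have order at least $-\mu$. Hence $\alpha_i\ge-\mu$, so $\Lambda\subseteq\tau^{-\mu}\cO^n$ and $\Lambda'\subseteq\tau^{-2\mu}\cO^n$. Finally, $M$ identifies $\Lambda'/\cO^n$ with $\Lambda/M\cO^n$, and $\dim(\cO^n/M\cO^n)=\mu$.
\end{proof}

It follows that orders of vanishing add up in blow-ups, even at different base points, provided that the potentials agree.

\begin{lemma}\label{lem:additive}
Let $A_1,\dots,A_N\in M(n,\K)$ have the same potentials and the same finite value $\mu=\val\det M_{A_s}$. For any $X_1,\dots,X_p\in M(N,\K)$ and any $k\ge2\mu$, the matrix
\[
\bM=\diag(A_1,\dots,A_N)+\sum_i\tau^{w_i}X_i\otimes l_ir_i\T
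\]
satisfies $\kappa_k(\bM)\ge N\mu$.
\end{lemma}

\begin{proof}
Let $\Lambda_s,\Lambda'_s$ be the Wong lattices of $A_s$. All the $\Lambda_s$ are equal to one lattice $\Lambda$. By Lemma~\ref{lem:lattice}~(2), $\bM$ induces a linear map
\[
\bigoplus_{s=1}^N\Lambda'_s/\cO^n\longrightarrow(\Lambda/\cO^n)^N .
\]
By Lemma~\ref{lem:lattice}~(3), the kernel of this map has dimension at least $N\mu$. It lies in the kernel of $\bM$ on $(\tau^{-k}\cO/\cO)^{nN}$, which has dimension $\kappa_k(\bM)$.
\end{proof}

\section{Toeplitz blow-ups and orders of vanishing}\label{sec:toeplitz}

\subsection{The construction}

Fix $d\ge1$, distinct nonzero $\beta_0,\dots,\beta_{\ell-1}\in\F$, and an indeterminate $\gamma$. For $1\le h<2d$ let
\[
c_h=\prod_{1\le f<2d,\ f\ne h}(1-\gamma^f).
\]
This is a polynomial in $\gamma$ of degree less than $2d^2$. Define polynomials $\varphi_j$ and $d\times d$ Toeplitz matrices $H_j$ by
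\begin{equation}\label{eq:curve}
\varphi_j(t)=\sum_{h=1}^{2d-1}c_h\beta_j^h\,t^h,\qquad
H_j=\big(c_{d+a-b}\,\beta_j^{d+a-b}\big)_{0\le a,b<d}.
\end{equation}

\begin{lemma}\label{lem:toeplitz}
Let $C_0,\dots,C_{\ell-1}\in M(s,\F)$, and suppose that some linear combination of them over an extension of $\F$ has corank at most $c$. Then $\sum_jH_j\otimes C_j$ has corank at most $cd+2\ell s^2$ over $\F(\gamma)$.
\end{lemma}

\begin{proof}
Let $\K=\F(\gamma)$ and $e=2\ell s$. We may assume $c\le s$, and also $d>e$, since otherwise the bound is trivial. Keep only $s-c$ columns of the $C_j$ on which the given combination is injective. Then
\begin{equation}\label{eq:noshrink}
\dim\sum_jC_jV\ge\dim V\qquad\text{for every } V\le\K^{s-c}.
\end{equation}
Identify $\K^d\otimes\K^{s-c}$ with the vectors $v(t)$ of polynomials of degree less than $d$. We show that $\sum_jH_j\otimes C_j$ is injective on the vectors of degree less than $d-e$. Its rank is then at least $(s-c)(d-e)$, which gives the lemma.

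Consider the power series
\[
\psi_j(t)=\sum_{h\ge1}\frac{\beta_j^h\,t^h}{1-\gamma^h},\qquad\text{which satisfy}\qquad
\psi_j(t)-\psi_j(\gamma t)=\frac{\beta_jt}{1-\beta_jt}.
\]
Up to a nonzero factor independent of $j$, the matrix $H_j$ sends a polynomial $g$ to the coefficients of $t^d,\dots,t^{2d-1}$ in $\psi_jg$.

\emph{Step 1: the series $1,\psi_0,\dots,\psi_{\ell-1}$ are linearly independent over $\K(t)$.} Otherwise take a relation $\sum_jg_j\psi_j=g$ over $\K(t)$ with the fewest nonzero $g_j$, normalized so that $g_{j_0}=1$. Replace $t$ by $\gamma t$ and subtract. The term $\psi_{j_0}$ disappears, so by minimality $g_j(\gamma t)=g_j(t)$ for all $j$. Thus the $g_j$ are constants, and
\[
g(t)-g(\gamma t)=\sum_j\frac{g_j\beta_jt}{1-\beta_jt}.
\]
As $\gamma$ is transcendental over $\F$, the right side has exactly one pole in the set $\{\beta_{j_0}^{-1}\gamma^i: i\in\mathbb Z\}$. If $g$ has no pole in this set, neither has the left side. Otherwise let $i_1$ and $i_2$ be the least and the greatest exponent $i$ at which $g$ has a pole. The left side then has poles at the two exponents $i_1-1$ and $i_2$. Both cases are contradictory.

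\emph{Step 2: a nonzero folded Wronskian.} Suppose that $v(t)\ne0$ has degree less than $d-e$ and lies in the kernel. Let $V\le\K^{s-c}$ be the span of its coefficient vectors, and let $E\le\K[t]$ be the span of its coordinates. These two spaces have the same dimension $r$, with $1\le r\le s$.

By~\eqref{eq:noshrink} there are linear forms $\xi_1,\dots,\xi_r$ that are independent on $\sum_jC_jV$. Put $g_{aj}=\xi_aC_jv(t)\in E$. The $r$ tuples $(g_{aj})_j$ are linearly independent over $\K$. Since $v$ is in the kernel, there are polynomials $p_a$ of degree less than $d$ such that
\[
R_a:=\sum_j\psi_jg_{aj}-p_a\equiv0\pmod{t^{2d}}\qquad(a=1,\dots,r).
\]
Let $f_1,\dots,f_{2r}$ consist of a basis of $E$ followed by $R_1,\dots,R_r$. By Step~1 these series are linearly independent over $\K$. Therefore
\[
W(t)=\det\big(f_b(\gamma^it)\big)_{0\le i<2r,\ 1\le b\le2r}
\]
is nonzero. Indeed, after a change of basis the $f_b$ have distinct orders $o_b$ in $t$, and the lowest coefficient of $W$ is then a nonzero multiple of the Vandermonde determinant $\det(\gamma^{io_b})$. Also, $t^{2dr}$ divides $W$, because $t^{2d}$ divides each of the last $r$ columns.

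\emph{Step 3: the degree of $W$.} From the column of $R_a$ subtract $\sum_j\psi_j(t)\,(g_{aj}(\gamma^it))_i$, which is a combination of the first $r$ columns. The $i$th entry of that column becomes
\[
-p_a(\gamma^it)-\sum_jg_{aj}(\gamma^it)\sum_{h=0}^{i-1}\frac{\beta_j\gamma^ht}{1-\beta_j\gamma^ht}.
\]
Multiplying this entry by $Q(t)=\prod_j\prod_{h=0}^{2r-1}(1-\beta_j\gamma^ht)$ gives a polynomial of degree less than $d+2r\ell$. So $Q^rW$ is a nonzero polynomial of degree less than
\[
r(d-e)+r(d+2r\ell)\le2dr .
\]
But it is divisible by $t^{2dr}$, a contradiction.
\end{proof}

\subsection{Computing orders of vanishing}

Call a matrix $M=A+\sum_{j=1}^m\tau^{w_j}z_jB_j$ \emph{admissible} if the $w_j$ are nonnegative integers and, for each $w$, the $B_j$ with $w_j=w$ span a space in $\rkone$. Over an extension field, choose rank one generators for each of these spaces, and form the matrix $M_A$ of Section~\ref{sec:lattice}. Each of $M$ and $M_A$ is obtained from the other by a linear substitution of the indeterminates, so $\val\det M=\val\det M_A$. Moreover, every blow-up $\sum_j\tau^{w_j}X_j\otimes B_j$ can be written as $\sum_i\tau^{w_i}X'_i\otimes l_ir_i\T$. Hence Lemma~\ref{lem:additive} applies to admissible matrices.

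We use the fact that ranks and determinants of matrices over $\Q$ and over finite fields are computable in $\NC$~\cite{Berk,Mul}. A finite field that is too small for some step is replaced by an extension of polynomial size, found by exhaustive search.

\begin{proposition}\label{prop:oracle}
Let $\F$ be $\Q$ or finite, and let $M$ be admissible with polynomially bounded weights. The rank of $M$ is computable in $\NC$. If $\det M\ne0$, then so is $\val\det M$.
\end{proposition}

\begin{proof}
Suppose first that $\det M\ne0$, and let $\mu=\val\det M$. Let $k=2n\max(1,w_1,\dots,w_m)$, so that $k\ge2\mu$. Put $s=nk$, $\ell=m+1$ and $d=2\ell s^2+1$, and consider
\[
\kappa=\kappa_k\Big(H_0\otimes A+\sum_{j=1}^m\tau^{w_j}H_j\otimes B_j\Big).
\]
The action of $z_0A+\sum_j\tau^{w_j}z_jB_j$ modulo $\tau^k$ is an $s\times s$ matrix, linear in $z_0,\dots,z_m$. It has corank $\mu$ when $z_0=1$ and the other $z_j$ are indeterminates. By Lemma~\ref{lem:toeplitz}, $\kappa<d\mu+d$.

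For a lower bound, replace $H_0$ by a matrix $Y$ of indeterminates, which cannot increase $\kappa$. Then multiply by $Y^{-1}\otimes I$. Lemma~\ref{lem:additive}, with all $A_s=A$, gives $\kappa\ge d\mu$. Thus $\mu=\lfloor\kappa/d\rfloor$.

The number $\kappa$ is the corank of a matrix of polynomial size over $\F[\gamma]$, with entries of polynomial degree. It is the least corank obtained by substituting for $\gamma$ each of polynomially many field elements. Over $\Q$ we use small integers for $\gamma$ and the $\beta_j$, so all entries have polynomial length.

Now let $M$ be any admissible matrix. Its rank does not depend on the weights. If $Z$ is an $n\times n$ matrix of new indeterminates, then $A+\sum_jz_jB_j+\tau Z$ is admissible and nonsingular. The order of its determinant is the corank of $M$, so the first case applies.
\end{proof}

Submatrices of admissible matrices, padded with zeros, are admissible. So we can also find in $\NC$ a nonsingular submatrix of maximum size. Keep the rows at which the rank of the initial segment of rows increases, and then do the same with the columns.

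\section{Halving the multiplicity}\label{sec:halving}

\subsection{The halving lemma}

Throughout this subsection, $\cB=\langle B_1,\dots,B_m\rangle\in\rkone$ consists of square matrices of size at most $n$. For a matrix $A$ with $\det(A+\sum_jz_jB_j)\ne0$, define its \emph{multiplicity} as
\[
\mu(A)=\val\det\Big(A+\tau\sum_jz_jB_j\Big).
\]
Then $0\le\mu(A)\le n$, and $\mu(A)=0$ exactly when $A$ is nonsingular. We use the construction~\eqref{eq:curve} with
\[
\ell=2m+1,\qquad d=32n^4\ell+1 .
\]

\begin{lemma}\label{lem:halving}
Let $A$ be a matrix over $\F$ with $\det(A+\sum_jz_jB_j)\ne0$. For indeterminates $\gamma,\lambda,t$ put
\[
A'(t)=A+\lambda\sum_{j=1}^m\varphi_j(t)B_j .
\]
Then $\mu(A'(t))\le\mu(A)/2$.
\end{lemma}

\begin{proof}
Write $\mu=\mu(A)$ and $\mu'=\mu(A'(t))$, and let $N=2d$ and $k=2n$. For a block matrix $\bA$ with $N\times N$ blocks of the size of $A$, define
\[
\nu(\bA)=\kappa_k\Big(\bA+\tau\sum_{j=1}^mX_j\otimes B_j\Big),
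\]
where the $X_j$ are $N\times N$ matrices of new indeterminates. This number is invariant under conjugation of $\bA$ by matrices $g\otimes I$. It cannot decrease when parameters of $\bA$ are specialized. We bound it from both sides for
\[
\bA_0=\begin{pmatrix}I_d\otimes A&0\\ \sum_{j=1}^mH_j\otimes B_j&I_d\otimes A\end{pmatrix}.
\]

\emph{The lower bound.} For an $N\times N$ matrix $Z$ let
\[
\bA(Z)=I_N\otimes A+\lambda\sum_{j=1}^m\varphi_j(Z)\otimes B_j .
\]
Take independent indeterminates $t_1,\dots,t_N$, and let $D=\diag(t_1,\dots,t_N)$. Then $\bA(D)=\diag(A'(t_1),\dots,A'(t_N))$. Fix rank one generators of $\cB$ over an extension of $\F$, all with weight $1$. The matrices $A'(t_s)$ differ only in the name of an indeterminate, so they have the same potentials and the same multiplicity $\mu'$. Lemma~\ref{lem:additive} gives $\nu(\bA(D))\ge N\mu'$.

The matrix $D$ is similar to the companion matrix of $\prod_s(z-t_s)$. The non-leading coefficients of this polynomial are algebraically independent. Specializing them to zero turns the companion matrix into the lower shift matrix $J$. Hence $\nu(\bA(J))\ge N\mu'$.

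The $(a,b)$ entry of $\varphi_j(J)$ is the coefficient of $t^{a-b}$ in $\varphi_j$. In $d\times d$ blocks this reads
\[
\varphi_j(J)=\begin{pmatrix}T_j&0\\H_j&T_j\end{pmatrix}
\]
for some $T_j$. Conjugation by $\diag(I_d,\lambda^{-1}I_d)$ turns $\lambda\varphi_j(J)$ into $\left(\begin{smallmatrix}\lambda T_j&0\\H_j&\lambda T_j\end{smallmatrix}\right)$. Specializing $\lambda$ to $0$ now gives $\bA_0$. Therefore
\begin{equation}\label{eq:lower}
\nu(\bA_0)\ge2d\mu'.
\end{equation}

\emph{The upper bound.} Consider the matrix
\[
P=\begin{pmatrix}y_0A&\tau\sum_{j=1}^my_{m+j}B_j\\ \sum_{j=1}^my_jB_j&y_0A\end{pmatrix},
\]
which is linear in the $\ell$ variables $y_0,\dots,y_{2m}$. Substitute $y_0=1$ and $y_j=y_{m+j}=z_j$, and write $X=\sum_jz_jB_j$ and $\tau=\sigma^2$. The determinant becomes
\[
\det\begin{pmatrix}A&\sigma X\\ \sigma X&A\end{pmatrix}=\det(A+\sigma X)\det(A-\sigma X).
\]
This has order $2\mu$ in $\sigma$, and so order $\mu$ in $\tau$. Thus the action of $P$ modulo $\tau^k$, a matrix of size at most $4n^2$, has corank $\mu$ at this substitution.

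By Lemma~\ref{lem:toeplitz}, substituting $H_j$ for every $y_j$ gives a matrix with $\kappa_k\le d\mu+32n^4\ell<d\mu+d$. The bound still holds when $H_0$ is replaced by a matrix $Y$ of indeterminates. Now multiply the first block row on the left, and the second block column on the right, by $Y^{-1}\otimes I$. The lower left block is unaffected, and the result is
\[
\bA_0+\tau\sum_{j=1}^m\begin{pmatrix}0&Y^{-1}H_{m+j}Y^{-1}\\0&0\end{pmatrix}\otimes B_j .
\]
This is a specialization of the matrix defining $\nu(\bA_0)$. Hence
\begin{equation}\label{eq:upper}
\nu(\bA_0)<d(\mu+1).
\end{equation}
Together, \eqref{eq:lower} and~\eqref{eq:upper} give $2\mu'<\mu+1$. Since both numbers are integers, $2\mu'\le\mu$.
\end{proof}

Let $\Omega$ be a set of $2d^2n+1$ nonzero elements of $\F$, and take the $\beta_j$ from $\Omega$. Define
\[
\cH_0=\big\{\,(\lambda\varphi_1(t),\dots,\lambda\varphi_m(t))\ :\ \gamma,\lambda,t\in\Omega\,\big\}\subseteq\F^m .
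\]
This set has size polynomial in $n$ and $m$. It does not depend on $A$ or on the $B_j$.

\begin{corollary}\label{cor:halving}
For $A$ as in Lemma~\ref{lem:halving}, there is $a\in\cH_0$ with $\mu(A+\sum_ja_jB_j)\le\mu(A)/2$.
\end{corollary}

\begin{proof}
The coefficient of $\tau^{\mu'}$ in $\det(A'(t)+\tau\sum_jz_jB_j)$ is a nonzero polynomial. Its degree in each of $\gamma,\lambda,t$ is at most $2d^2n$. So it remains a nonzero polynomial in $z$ at some point of $\Omega^3$.
\end{proof}

\subsection{The hitting set and the parallel algorithm}

\begin{proof}[\bf Proof of Theorem~\ref{thm:hit}]
Let $q(n,m)=2d^2n+2$, and let $\cH$ be the set of all sums of $\lfloor\log_2n\rfloor+1$ elements of $\cH_0$, with repetitions allowed. It has the stated size.

Given $A$ and the $B_j$, restrict them to a nonsingular submatrix of $A+\sum_jz_jB_j$ of maximum size. The restricted space is still in $\rkone$, and the restricted $A$ has multiplicity at most $n$. Adding an element of $\cB$ to $A$ preserves the hypothesis of Lemma~\ref{lem:halving}. We may therefore apply Corollary~\ref{cor:halving} $\lfloor\log_2n\rfloor+1$ times. The multiplicity is then zero, so the submatrix is nonsingular at a point of $\cH$.
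\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:nc}]
Passing to a basis of $\cB$, we may assume $m\le n^2$. Suppose first that $|\F|\ge q(n,m)$. Use Proposition~\ref{prop:oracle} to restrict to a nonsingular submatrix of maximum size. Then repeat the following round $\lfloor\log_2n\rfloor+1$ times.
\begin{enumerate}
\item For all $a\in\cH_0$ in parallel, compute $\mu(A+\sum_ja_jB_j)$ by Proposition~\ref{prop:oracle}.
\item Take the first $a$ with the least value, and replace $A$ by $A+\sum_ja_jB_j$.
\end{enumerate}
By Corollary~\ref{cor:halving} the last matrix is nonsingular. The sum of the chosen vectors $a$ therefore gives a matrix of maximum rank in the original $A+\cB$. Over $\Q$ we take $\Omega=\{1,\dots,2d^2n+1\}$. Every coefficient vector that occurs is a sum of $O(\log n)$ elements of the fixed set $\cH_0$, so it has polynomial length.

Suppose now that $n+1\le|\F|<q(n,m)$. Run the algorithm over an extension with at least $q(n,m)$ elements. Its degree $c$ can be bounded by an absolute constant. Write the resulting coefficient vector as $\sum_{i=1}^c\omega_ia^{(i)}$, where the $\omega_i$ form a basis of the extension and $a^{(i)}\in\F^m$. The chosen minor of
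\[
A+\sum_{i=1}^cy_i\sum_{j=1}^ma^{(i)}_jB_j
\]
is a nonzero polynomial in $y_1,\dots,y_c$ of degree at most $n$. We find a non-root over $\F$ by trying, in parallel, all points of a grid of size $(n+1)^c$.
\end{proof}

\section{Linear matroid intersection}\label{sec:matroid}

Let $L$ and $R$ be matrices with columns $l_1,\dots,l_m$ and $r_1,\dots,r_m$. We use the same letters for their column matroids. By the Cauchy--Binet formula, the rank of $\sum_ix_il_ir_i\T$ is the largest size of a common independent set. By Proposition~\ref{prop:oracle} we can find a nonsingular submatrix of that size, and delete the other rows of $L$ and $R$. So it suffices to treat $n\times m$ matrices that have a common base.

For $u\in\mathbb Z^m$, let $L^u$ be the matroid whose bases are the bases of $L$ of minimum $u$-weight. We recall how to represent it. Find one such base $S$ by the greedy rule, which needs only the ranks of the initial segments of the sorted columns. Form $\operatorname{adj}(L_S)L$, with rows indexed by $S$. By minimality of $S$, a nonzero entry in position $(s,i)$ has $u_s\le u_i$. Replacing the entries with $u_s<u_i$ by zero gives a representation of $L^u$, computed in $\NC$.

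The connected components of a matroid can be read from the support of a representation in this standard form. It follows that the components of $L^u$ refine those of $L$, and that $u$ is constant on each of them.

The potentials of Section~\ref{sec:lattice} give a weight splitting that we can compute.

\begin{lemma}\label{lem:split}
Given polynomially bounded weights $w_i\ge0$, one can compute in $\NC$ a polynomially bounded $\alpha\in\mathbb Z^m$ such that the common bases of $L^\alpha$ and $R^{w-\alpha}$ are exactly the common bases of $L$ and $R$ of minimum $w$-weight.
\end{lemma}

\begin{proof}
Let $M=\sum_i\tau^{w_i}x_il_ir_i\T$. By Cauchy--Binet, $\mu=\val\det M$ is the minimum weight of a common base. Define $\alpha$ by~\eqref{eq:potential}. For a unit vector $v$ we have
\[
r_i\T M^{-1}v=-\det\begin{pmatrix}M&v\\r_i\T&0\end{pmatrix}\Big/\det M .
\]
Both matrices on the right are admissible. So Proposition~\ref{prop:oracle} computes $\alpha$, and $\alpha$ is polynomially bounded.

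Let the columns of $Q'$ be a basis of $\Lambda'$. Then the columns of $Q=MQ'$ are a basis of $\Lambda$. The vectors $Q^{-1}\tau^{\alpha_i}l_i$ have entries in $\cO$ by the definition of $\Lambda$. So do the vectors $\tau^{w_i-\alpha_i}r_i\T Q'$, by Lemma~\ref{lem:lattice}~(1). Taking determinants, we get
\[
\alpha(S)\ge\val\det Q,\qquad (w-\alpha)(S')\ge-\val\det Q'
\]
for every base $S$ of $L$ and every base $S'$ of $R$. The two bounds add up to $\mu$. A common base therefore has weight $\mu$ exactly when it attains both. Such a base exists, so the two bounds are the minimum weights in $L$ and in $R$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:matroid}]
In the weighted case, shift the weights to be nonnegative and apply Lemma~\ref{lem:split} once. It remains to find some common base.

Let $\Gamma(L,R)$ be the bipartite multigraph whose vertices are the components of $L$ and the components of $R$. Each element is an edge joining the two components that contain it. All bases of a matroid have the same number of elements in a given component. Hence the symmetric difference of two distinct common bases contains a cycle of $\Gamma$. So if $\Gamma$ is a forest, the common base is unique. It then consists of the elements whose deletion lowers the rank of $\sum_ix_il_ir_i\T$, and Proposition~\ref{prop:oracle} finds them.

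Suppose that $\Gamma=\Gamma(L,R)$ has no cycle of length at most $g$, where $g$ is a power of two. This holds initially with $g=1$. We show how to replace $g$ by $2g$.

There are at most $(2m)^4$ cycles of length at most $2g$. For $g=1$ this is clear. For $g\ge2$, such a cycle is a concatenation of four paths of length at most $g/2$, and each of these paths is determined by its ends.

The \emph{circulation} of a weight function on a cycle is the alternating sum of its values. For the weights $2^i$, every circulation is a nonzero integer of absolute value less than $2^{m+1}$. Consequently, for one of the first $(m+1)(2m)^4+1$ primes $p$, the weights $w_i=2^i\bmod p$ have nonzero circulation on all cycles of length at most $2g$.

For this $w$ take $\alpha$ from Lemma~\ref{lem:split}, and let $\Gamma'=\Gamma(L^\alpha,R^{w-\alpha})$. On a cycle of $\Gamma'$, consecutive edges alternately have the same value of $\alpha$ and the same value of $w-\alpha$. So $w$ has circulation zero on it. Since components are only refined, this cycle is a closed trail of the same length in $\Gamma$. If the length were at most $2g$, the trail would be a single cycle of $\Gamma$, as every cycle of $\Gamma$ is longer than $g$. That contradicts the choice of $w$. Thus $\Gamma'$ has no cycle of length at most $2g$.

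The algorithm tries all these primes in parallel, computes the girth of each resulting graph $\Gamma'$, and keeps a pair of matroids for which it exceeds $2g$. The new pair has a common base, and all its common bases are common bases of the old pair. After $O(\log m)$ rounds the graph is a forest.

It remains to control the length of the entries over $\Q$. We have $(L^u)^\alpha=L^{Ku+\alpha}$ whenever $K>\sum_i|\alpha_i|$. So we keep the accumulated weights, which have $O(\log^2 m)$ bits, and compute each representation afresh from the input matrices. Its entries are then zero or, up to sign, minors of the input.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

The rank one hypothesis enters our proof of the halving lemma only through Lemma~\ref{lem:additive}. That lemma fails for skew-symmetric generators of rank two, since the space of $3\times3$ skew-symmetric matrices is singular but has nonsingular blow-ups. For this reason we do not obtain an $\NC$ algorithm for matching in general graphs or for linear matroid parity. These are the most interesting questions left open here.

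Our hitting set uses fresh parameters in each of the $O(\log n)$ rounds, and we do not know whether polynomial size is possible. Finally, the question of~\cite{IKQS} about finding a matrix of maximum rank over very small fields remains open when the rank one generators are unknown. When they are given and $A=0$, Theorem~\ref{thm:matroid} finds such a matrix in $\NC$ over every finite field.

\end{document}
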